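\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Fr}{\mathrm{Fr}}
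\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\rss}{r^{\mathrm{ss}}}

\title[Frobenius on Picard modular surfaces]{Semisimplicity of Frobenius for Picard modular surfaces at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a CM field, and let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_3(\A_E)$ of weight $0$. We prove that its Galois representation is Frobenius-semisimple at every finite place that is not split over the maximal totally real subfield, unless the local parameter contains a conjugate-symplectic character with multiplicity two. In particular, Frobenius is a scalar at any such place where the three Satake parameters coincide.

For Picard modular surfaces of parahoric level and good reduction, we deduce Tate's semisimplicity conjecture for divisor classes at inert primes, and the full semisimplicity conjecture of Grothendieck and Serre at ramified primes.
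\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective variety over a finite field $k$. A conjecture of Grothendieck and Serre predicts that Frobenius acts semisimply on the cohomology of $Y$. The special case of the eigenvalue $1$ on $\h^{2i}(Y_{\overline{k}},\Q_\ell(i))$ is one of Tate's conjectures \cite[\S2]{Tat94}: it says that the dimension of the space of Tate classes is the order of the pole of $\zeta(Y,s)$ at $s=i$. Semisimplicity is a theorem of Weil for curves and abelian varieties, and follows for varieties whose cohomology is built from theirs, such as K3 surfaces. Little is known beyond this.

The same question arises in the Langlands programme, where local-global compatibility is proved only after Frobenius-semisimplification. At an unramified place, nothing is lost if the Satake parameters are distinct. The problem lies with the \emph{irregular} places, where they are repeated. It is open there even for classical modular forms of weight at least $3$; for weight $2$, see Coleman--Edixhoven \cite{CE98}.

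In this paper we study Picard modular surfaces, and the $3$-dimensional Galois representations in their cohomology. These are not in general built from abelian varieties. We prove:
\begin{itemize}
\item Frobenius-semisimplicity of these representations at non-split places, outside one explicit family of local parameters,
\item and, as a consequence, Tate's semisimplicity conjecture for these surfaces at inert primes, and the Grothendieck--Serre conjecture at ramified primes.
\end{itemize}

\subsection{Galois representations at non-split places}
Let $E$ be a CM field, with maximal totally real subfield $F$ and complex conjugation $c$. Let $v\mid p$ be a place of $F$ that does not split in $E$, let $w$ be the place above it, and let $q$ be the order of the residue field of $v$. A character of $E_w^\times$ is \emph{conjugate-orthogonal} if it is trivial on $F_v^\times$, and \emph{conjugate-symplectic} if its restriction to $F_v^\times$ is the quadratic character of $E_w/F_v$.

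Let $\Pi$ be a cuspidal automorphic representation of $\GL_3(\A_E)$ with $\Pi^c\cong\Pi^\vee$. Suppose it has \emph{weight $0$}, that is, $\Pi_\infty$ has the infinitesimal character of the trivial representation. Fix a prime $\ell$, possibly equal to $p$, and an isomorphism $\Qlb\cong\C$. There is an attached representation $\rho_\Pi:G_E\to\GL_3(\Qlb)$, which we normalise so that $\rho_\Pi^c\cong\rho_\Pi^\vee$. Local-global compatibility \cite{Car12,Car14} says that
\begin{equation}\label{eq:lgc}
\WD\big(\rho_\Pi|_{G_{E_w}}\big)^{\mathrm{F\text{-}ss}}\cong\rec(\Pi_w).
\end{equation}
We call $\Pi_w$ \emph{exceptional} if $\rec(\Pi_w)\cong\chi\oplus\chi\oplus\eta$ for characters $\chi\neq\eta$, with $\chi$ conjugate-symplectic.

\begin{thmintro}\label{thm:A}
If $\Pi_w$ is not exceptional, then $\WD(\rho_\Pi|_{G_{E_w}})$ is Frobenius-semisimple, and hence isomorphic to $\rec(\Pi_w)$.
\end{thmintro}

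There is no condition on $p$, on $\ell$, or on the ramification of $E$ and $\Pi$. An unramified $\Pi_w$ is exceptional only when $v$ is inert and the Satake parameters are $\{-1,-1,1\}$.

\subsection{Picard modular surfaces}
Let $\bV$ be a $3$-dimensional hermitian space over $E$, of signature $(2,1)$ at one real place $\tau_0$ of $F$ and $(3,0)$ at the others. For a neat open compact $K=K_vK^v\subset\U(\bV)(\A_{F,f})$, let $X_K$ be the Shimura variety attached to $\mathrm{Res}_{F/\Q}\U(\bV)$ and the homomorphism $z\mapsto\mathrm{diag}(1,1,\overline{z}/z)$ at $\tau_0$. This is a smooth surface over $E$, projective if $F\neq\Q$. Write $\IH^2(X_K)$ for the $\Qlb$-intersection cohomology of its minimal compactification over $\overline{E}$.

\begin{thmintro}\label{thm:B}
Suppose $K_v$ contains an Iwahori subgroup, and consider the Weil--Deligne representation of $\IH^2(X_K)$ at $w$.
\begin{enumerate}
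\item If $v$ ramifies in $E$, it is Frobenius-semisimple.
\item If $v$ is inert in $E$, geometric Frobenius acts by a scalar on each of its generalised eigenspaces, except possibly that of $-q^2$.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{cor:C}
Suppose further that $\ell\neq p$, and that $X_K$ (or its smooth toroidal compactification, if $F=\Q$) has a smooth projective model over $\cO_{E_w}$, with special fibre $Y$.
\begin{enumerate}
\item If $v$ ramifies in $E$, then Frobenius acts semisimply on the $\ell$-adic cohomology of $Y$ in every degree.
\item If $v$ is inert in $E$, then for any odd degree extension $k$ of the residue field of $w$,
\[
\dim\h^2(Y_{\overline{k}},\Q_\ell(1))^{G_k}=-\mathrm{ord}_{s=1}\,\zeta(Y_k,s).
\]
In particular, the left-hand side is independent of $\ell$.
\end{enumerate}
\end{corintro}

Note that smooth models do arise at odd ramified places, for one of the two classes of special parahoric subgroups. This was observed by Richarz \cite[Prop.~4.16]{Arz09}.

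\subsection{Methods and earlier work}
Fayad--Nekov\'a\v{r} \cite{FN19} and Lee \cite{Lee22} prove that the \emph{global} Galois action on parts of the cohomology of certain Shimura varieties is semisimple. These arguments use Frobenius elements with distinct eigenvalues, and do not address a given irregular place. Xiao--Zhu \cite{XZ17}, following Tian--Xiao \cite{TX19} in the Hilbert case, prove the Tate conjecture for those parts of the cohomology of the special fibre whose Satake parameter is sufficiently general. For $\U(3)$ this excludes $\{1,1,1\}$, where the intersection matrix of the supersingular curves degenerates. That is the main case treated here.

The proof plays two pairings against each other. Let $\nu$ be the logarithm of the unipotent part of Frobenius.
\begin{itemize}
\item At a non-split place, conjugate self-duality gives a bilinear form for which $\nu$ is skew. If $\Pi_w$ is not exceptional and $\nu\neq0$, this forces $\nu$ to be a single Jordan block of size $3$.
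\item On the special fibre of a Picard modular surface, the Hodge index theorem splits $\h^2$ into an algebraic and a transcendental part. On the first, $\nu=0$. On the second, Frobenius satisfies a \emph{quadratic} equation over the Hecke algebra, although the Hecke polynomial is cubic. Hence $\nu^2=0$.
\end{itemize}
The quadratic equation comes from the congruence relation on the ordinary locus, due to B\"ultel--Wedhorn \cite{BW06} and Moonen \cite{Moo04} when $p$ is unramified. Our reductions introduce ramification at $p$, so we prove the form that we need directly. We do this on integral models of the kind introduced by Rapoport--Smithling--Zhang \cite{RSZ20,RSZ21}. The passage from an identity at the generic point to one in cohomology is the argument of Bloch--Srinivas \cite{BS83}.

\subsection{The remaining cases}
We prove nothing at split places, or in non-zero weight, and we do not settle the exceptional case. The eigenvalue $-q^2$ in Theorem \ref{thm:B} contains a known difficulty. Let $f$ be a newform of weight $3$ and level prime to $p$, and let $E$ be imaginary quadratic with $p$ inert. A twist of the base-change of $f$ contributes to the endoscopic part of some $\IH^2(X_K)$, and a repeated Hecke root at $p$ would give a repeated conjugate-symplectic character. The weight $3$ case of the problem of \cite{CE98} is therefore of exceptional type.

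\subsection*{Structure of the paper}
In \S\ref{sec:WD} we classify the possible failures of semisimplicity. In \S\ref{sec:model} we study the ordinary points of a Picard modular surface at an inert prime, and in \S\ref{sec:transcendental} we use them to prove that $\nu^2=0$. The main theorems are deduced in \S\ref{sec:proofs}.

\section{Weil--Deligne representations at non-split places}\label{sec:WD}

\subsection{Basic notation}\label{sec:notation}
Let $L/\Q_p$ be finite, with Weil group $W_L$, and let $\deg:W_L\to\Z$ send geometric Frobenius to $1$. For an $\ell$-adic representation $\rho$ of $G_L$ (de Rham, if $\ell=p$), we write $\WD(\rho)$ for its Weil--Deligne representation.

If $(r,N)$ is a Weil--Deligne representation, there is a unique nilpotent endomorphism $\nu$, commuting with $r$ and $N$, such that
\[
\rss(g):=r(g)\exp(-\deg(g)\nu)
\]
is a semisimple representation \cite[\S8]{Del73}. Frobenius-semisimplicity means that $\nu=0$. The operator $\nu$ is functorial and is unchanged by character twists. It becomes $-\nu^{t}$ on the dual, and is multiplied by the residue degree on restriction to a finite extension of $L$. The conditions $\nu=0$ and $\nu^2=0$ are thus insensitive to these three operations, and they pass to subrepresentations.

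\subsection{Conjugate-orthogonal representations}
Let $\Delta\subset\Delta'$ be a subgroup of index $2$, and let $s\in\Delta'\setminus\Delta$. As in \cite[\S3]{GGP12}, a representation $r$ of $\Delta$ is \emph{conjugate-orthogonal} if it carries a non-degenerate bilinear form $B$ with
\begin{equation}\label{eq:B}
B\big(r(g)x,r(sgs^{-1})y\big)=B(x,y),\qquad B(y,x)=B\big(x,r(s^2)y\big).
\end{equation}
Equivalently, $\mathrm{Ind}_\Delta^{\Delta'}r$ has an invariant non-degenerate symmetric form for which $r$ is isotropic. This formulation does not involve $s$, and is preserved by $\WD$. Since $v$ is not split, it follows that if $\rho$ is conjugate-orthogonal for $G_E\subset G_F$, then $\WD(\rho|_{G_{E_w}})$ is conjugate-orthogonal for $W_{E_w}\subset W_{F_v}$.

If $\chi$ is a character of $W_{E_w}$ with $\chi^c=\chi^{-1}$, then $\chi(s^2)=\pm1$. By class field theory, the sign is $+1$ if $\chi$ is conjugate-orthogonal in the sense of the introduction, and $-1$ if it is conjugate-symplectic.

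\begin{proposition}\label{prop:local}
Let $(r,N)$ be a Weil--Deligne representation of $W_{E_w}$ of dimension at most $3$, with $r$ conjugate-orthogonal. Suppose $\nu\neq0$. Then $N=0$, the representation $\rss$ is a sum of characters, and one of the following holds:
\begin{itemize}
\item[(a)] $\rss$ contains a conjugate-symplectic character $\chi$ with multiplicity exactly $2$, and $\nu$ is supported on the $\chi$-isotypic part;
\item[(b)] $\rss\cong\chi^{\oplus3}$ with $\chi$ conjugate-orthogonal, and $\nu^2\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
The form $B$ identifies the conjugate of $r$ with its dual. By functoriality we have
\[
B(\nu x,y)+B(x,\nu y)=0,
\]
so the first identity in \eqref{eq:B} also holds for $\rss$.

As $\rss$ has a non-zero nilpotent endomorphism, it has a repeated constituent. For reasons of dimension this is unique, and is a character $\chi$, and there is at most one further constituent, also a character. Conjugate duality preserves multiplicities, so it fixes each constituent. In particular no two constituents differ by the norm character, whence $N=0$. It also follows that $B$ is non-degenerate on the $\chi$-isotypic part $P$, on which $\nu$ is supported.

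Let $u=\exp(\tfrac12\deg(s^2)\nu)$. Then $u$ preserves $B$, and $r(s^2)=\chi(s^2)u^2$ on $P$. The form $B'(x,y):=B(x,uy)$ on $P$ satisfies
\[
B'(y,x)=B\big(ux,r(s^2)y\big)=\chi(s^2)B'(x,y),
\]
and $\nu$ is skew for $B'$. Suppose $\dim P=2$. Since $\mathfrak{so}_2$ contains no non-zero nilpotent matrix, $B'$ is alternating, giving (a). If $\dim P=3$, then $B'$ must be symmetric. Every non-zero nilpotent element of $\mathfrak{so}_3$ is a single Jordan block, giving (b).
\end{proof}

\section{Picard modular surfaces at an inert prime}\label{sec:model}

Throughout \S\ref{sec:model} and \S\ref{sec:transcendental}, we assume:
\begin{itemize}
\item[(H)] $F\neq\Q$, the place $v$ is inert in $E$, and every other $p$-adic place of $F$ splits in $E$.
\end{itemize}
We allow $p$ to ramify in $F$. Let $\varpi$ be a uniformiser of $F_v$, and write $d=[F_v:\Q_p]$ and $q=p^f$. Rescaling the form on $\bV$, we may suppose that $\bV_v$ contains a self-dual lattice, and we take $K_v$ to be its stabiliser. For each other place $u\mid p$ of $F$, fix a place $\tilde u$ of $E$ above it and a lattice $\Lambda_{\tilde u}\subset\bV\otimes_EE_{\tilde u}$. We take $K^v=K^p\prod_uK_u$, with $K_u\subset\GL(\Lambda_{\tilde u})$ any open subgroup and $K^p$ sufficiently small.

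\subsection{An integral model}
Let $L$ be a finite extension of $E_w$ containing all conjugates of $E$, with ring of integers $\cO$ and residue field $k$. Let $\varphi_0:E\to L$ be the natural embedding, and identify $\overline{L}$ with $\C$ so that $\varphi_0$ lies over $\tau_0$. Choose a CM type $\Phi\subset\Hom(E,L)$ that contains $\varphi_0$, and contains no embedding inducing one of the places $\tilde u$.

As $E/F$ is unramified above $p$, there is a totally imaginary element of $E$, with any prescribed signs, that generates the different at $p$. After enlarging $L$, there is thus an abelian scheme $A_0/\cO$ with complex multiplication by $\cO_E$ of type $\Phi$ and a compatible prime-to-$p$ polarisation. We also take $L$ large enough that the components of $X_{K,L}$ are geometrically connected. Write $Q=\#k=q^{2n}$.

Let $R=\cO_E\otimes_\Z\cO$, and for $\Psi\subset\Hom(E,L)$, let $J_\Psi=\ker(R\to\prod_{\varphi\in\Psi}\cO)$. Put
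\[
J=J_{\Phi\cup\{\overline{\varphi}_0\}}\ \subset\ J'=J_{\Phi\setminus\{\varphi_0\}}.
\]
By (H), complex conjugation acts freely on the connected components of $\mathrm{Spec}\,R$. In particular $\varphi_0$ and $\overline{\varphi}_0$ lie on different components.

Let $A$ be an abelian scheme of dimension $3[F:\Q]$ over an $\cO$-scheme $S$, with an action of $\cO_E$. Then $\cH=\h_1^{\mathrm{dR}}(A/S)$ is locally free of rank $3$ over $R\otimes_\cO\cO_S$ (see \cite[3.23]{RZ96}). Hence
\[
J'\cH/J\cH=\cH_{\varphi_0}\oplus\cH_{\overline{\varphi}_0}
\]
is a sum of two vector bundles of rank $3$. Write $\Fil=\ker(\cH\to\mathrm{Lie}\,A)$.

\begin{definition}\label{def:model}
Let $\cX/\cO$ classify tuples $(A,\iota,\lambda,\eta)$ up to prime-to-$p$ isogeny, where:
\begin{enumerate}
\item $A$ is an abelian scheme of dimension $3[F:\Q]$, with an action $\iota$ of $\cO_E\otimes\Z_{(p)}$, and $\lambda$ is a prime-to-$p$ polarisation inducing $c$ on $E$;
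\item we have $J\cH\subset\Fil\subset J'\cH$, and $\Fil/J\cH$ is the sum of a line in $\cH_{\varphi_0}$ and a plane in $\cH_{\overline{\varphi}_0}$;
\item $\eta$ is a $K^v$-orbit of level structures, each consisting of an isometry
\[
\Hom_E(V^pA_0,V^pA)\cong\bV\otimes_\Q\A_f^p
\]
and isomorphisms $\Hom_{\cO_E}(T_{\tilde u}A_0,T_{\tilde u}A)\cong\Lambda_{\tilde u}$.
\end{enumerate}
\end{definition}

Here $V^p$ is the rational prime-to-$p$ Tate module, and the hermitian form in (3) is given by the two polarisations. By (2) and the choice of $\Phi$, each $A[\tilde u^\infty]$ is \'etale, so (3) makes sense. Condition (2) is closed, and $\cX$ is a quasi-projective scheme. Its generic fibre is $X_{K,L}$ by \cite[\S3]{RSZ20}, where we take the fibre over the fixed point $A_0$. (Replacing the reflex embedding of $E$ by its conjugate affects nothing below, as $c$ fixes $w$.)

\begin{proposition}\label{prop:smooth}
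The scheme $\cX$ is smooth and projective over $\cO$, of relative dimension $2$.
\end{proposition}

\begin{proof}
By Serre--Tate and Grothendieck--Messing theory, deformations along a square-zero thickening correspond to $R$-stable Lagrangian lifts of $\Fil$ satisfying (2). Choose one component of $\mathrm{Spec}\,R$ from each conjugate pair, including that of $\varphi_0$. This decomposes $\cH=\cH'\oplus\cH''$ into isotropic summands in perfect duality. An $R$-stable Lagrangian is the sum of an $R$-stable subbundle of $\cH'$ and its annihilator in $\cH''$.

The subbundles $J\cH$ and $J'\cH$ are exact annihilators of each other, since $J^cJ'=0$ and their ranks are complementary. It therefore suffices to impose (2) on $\cH'$, where it amounts to choosing a line in $\cH_{\varphi_0}$. Deformations thus correspond to lifts of a line in a bundle of rank $3$, which proves smoothness.

For properness, consider a point of the generic fibre over a discretely valued field, with $A$ semistable. The rational character group of the toric part of its reduction is an $E$-vector space. If it were non-zero, every embedding of $E$ would occur in $\mathrm{Lie}\,A$. But $\overline{\varphi}$ does not occur for $\varphi\in\Phi\setminus\{\varphi_0\}$, and this set is non-empty as $F\neq\Q$. So $A$ has good reduction, and the point extends.
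\end{proof}

\subsection{Ordinary points}
Let $\kappa\supset k$ be algebraically closed, and let $x=(A,\iota,\lambda,\eta)\in\cX(\kappa)$. We call $x$ \emph{ordinary} if $A[w^\infty]$ is not isoclinic.

The ring $\cO_{E_w}\otimes_{\Z_p}W(\kappa)$ is a product of $2f$ discrete valuation rings with uniformiser $\varpi$. The covariant Dieudonn\'e module of $A[w^\infty]$ decomposes accordingly as $D=\bigoplus_{i\in\Z/2f}D_i$, with each $D_i$ free of rank $3$. We index the factors so that the Verschiebung $\sV$ maps $D_{i+1}$ to $D_i$. Let $m_i$ be the number of elements of $\Phi$ belonging to the $i$th factor, so that $\sum m_i=d$. Let $i_+$ and $i_-$ be the indices of $\overline{\varphi}_0$ and $\varphi_0$. As $\sV D/pD$ is the $w$-part of $\Fil$, condition (2) says that
\begin{equation}\label{eq:lie}
\begin{aligned}
\sV D_{i+1}&=\varpi^{m_i}D_i&&\text{if }i\neq i_\pm,\\
\sV D_{i+1}&\subset\varpi^{m_i}D_i&&\text{with colength $1$, if }i=i_+,\\
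\sV D_{i+1}&\supset\varpi^{m_i}D_i&&\text{with colength $1$, if }i=i_-.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:split}
Suppose $x$ is ordinary.
\begin{enumerate}
\item We have $A[w^\infty]=\cG_{-1}\oplus\cG_0\oplus\cG_1$, where $\cG_j$ has height $2d$, and its Dieudonn\'e module $D^j$ satisfies $\sV^{2f}D^j=\varpi^{d+j}D^j$. The polarisation pairs $\cG_j$ with $\cG_{-j}$.
\item The integers $m_{i,j}$ defined by $\sV D^j_{i+1}=\varpi^{m_{i,j}}D^j_i$ are independent of $x$.
\item The point $x$ has a lift $\tilde x$, over a complete discrete valuation ring of characteristic $0$, to which the decomposition in \emph{(1)} lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=\varpi^{-d}\sV^{2f}$, a semilinear bijection of $D_i[1/p]$. By \eqref{eq:lie}, both $\varpi\theta$ and $\varpi\theta^{-1}$ preserve $D_i$. The three $\varpi$-adic slopes of $\theta$ thus lie in $[-1,1]$. They are symmetric about $0$ by the polarisation, and are not all zero, so they are distinct. A slope of multiplicity one is an integer, so they are $-1,0,1$.

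Now $D_i$ is the direct sum of a part on which $\varpi\theta$ is bijective and a part on which it is topologically nilpotent. Hence the projector onto slope $-1$ preserves $D_i$. Using $\varpi\theta^{-1}$, so does the projector onto slope $1$. This holds for every $i$, proving (1).

By \eqref{eq:lie}, we have $m_{i,j}=m_i$ with two exceptions: one summand gains $1$ at $i_+$, and one loses $1$ at $i_-$. As $\sum_im_{i,j}=d+j$, these summands are $\cG_1$ and $\cG_{-1}$ respectively, proving (2).

Let $e_j$ be the projector onto $\cG_j$. We have just seen that the line in $\cH_{\varphi_0}$ defined by $\Fil$ is $e_{-1}\cH_{\varphi_0}$. Lift $x$ successively over the artinian quotients of $\cO\otimes_{W(k)}W(\kappa)$ as in Proposition \ref{prop:smooth}, at each step choosing the line $e_{-1}\cH_{\varphi_0}$ in the value of the crystal. The $e_j$ preserve the resulting subbundle of $\cH'$. They also preserve its annihilator, since the Rosati involution permutes them. They therefore lift at each step, proving (3).
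\end{proof}

\begin{lemma}\label{lem:dense}
The generic points of $\cX_k$ are ordinary.
\end{lemma}

\begin{proof}
The isoclinic locus is closed, by Grothendieck's specialisation theorem. By Proposition \ref{prop:smooth}, it suffices to find a point with ordinary reduction on each component of $X_{K,\overline{L}}$. Hecke translation permutes these components transitively and preserves the isogeny class of $A$, so it is enough to find one such point.

Let $F_1/F$ be a totally real quadratic extension with $F_1\otimes_FF_v\cong E_w$, and let $E_1=EF_1$. Choose $\delta\in F_1^\times$ that is negative at exactly one real place, lying over $\tau_0$, and equip $E_1$ with the form $\mathrm{Tr}_{E_1/E}(\delta xy^c)$. Hermitian spaces are classified by their signatures and discriminant, so $\bV$ is the orthogonal sum of $E_1$ and a totally positive line. This gives a special point of $X_K$ at which $A$ is isogenous to $A_1\times A_0$, where $A_1$ has complex multiplication by $E_1$. Its type $\Phi_1$ is obtained from the set of all extensions of elements of $\Phi$ by conjugating one extension of $\varphi_0$.

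There are two places of $E_1$ above $w$, each of degree $2d$ over $\Q_p$, and complex conjugation swaps them. They are therefore induced by $d-1$ and $d+1$ elements of $\Phi_1$. By the Shimura--Taniyama formula, the reduction of $A_1[w^\infty]$ has slopes $(d\pm1)/2d$, and is not isoclinic.
\end{proof}

\subsection{Isogenies and Frobenius}
By a \emph{$w$-isogeny} between points of $\cX$, we mean a quasi-isogeny that respects $\iota$, $\lambda$ and $\eta$, and is an isomorphism on the part of the $p$-divisible group away from $w$.

Let $x$ be ordinary, and let $t$ be the quasi-isogeny of $A[w^\infty]$ that acts by $\varpi^j$ on $\cG_j$. This preserves the polarisation. For each $m\in\Z$, there is thus a unique point $x_m\in\cX(\kappa)$ admitting a $w$-isogeny $\psi:x\to x_m$ such that $\psi t^{-m}$ is an isomorphism of $w$-divisible groups. We have $(x_m)_{m'}=x_{m+m'}$. Let $\Fr$ denote the $Q$-power Frobenius endomorphism of $\cX_k$.

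\begin{proposition}\label{prop:isogenies}
Let $x$ be ordinary.
\begin{enumerate}
\item If $\psi:x\to x'$ is a $w$-isogeny, then $x'=x_m$ for some $m$. If $\varpi\psi$ and $\varpi\psi^{-1}$ are isogenies of $w$-divisible groups, we may take $|m|\leq1$.
\item We have $\Fr(x)=x_n$, recalling that $Q=q^{2n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), the point $x'$ is ordinary and $\psi$ respects slopes. So $\psi(D_i^j)=\varpi^{c_{i,j}}D_i'^{\,j}$ for some integers $c_{i,j}$. By Lemma \ref{lem:split}(2), $c_{i,j}=c_j$ is independent of $i$. Compatibility with the polarisations gives $c_j+c_{-j}=0$. Both claims follow, with $m=c_1$.

For (2), let $\pi_0\in\cO_E$ be the Frobenius endomorphism of $A_{0,k}$. Then $\pi_0\pi_0^c=Q$, so $\pi_0$ has valuation $nd$ at $w$. Consider
\[
\psi=\Fr_A\circ\iota(\pi_0)^{-1}:A\longrightarrow A^{(Q)}.
\]
This respects $\iota$ and $\lambda$. It respects $\eta$, as the level structure of $\Fr(x)$ is obtained from that of $x$ via $y\mapsto\Fr_A\circ y\circ\pi_0^{-1}$. At each $\tilde u$, both $\Fr_A$ and $\pi_0$ are isomorphisms, since the groups there are \'etale. So $\psi$ is an isomorphism at $\tilde u$, and by duality at $\tilde u^c$. At $w$, the isogeny $\Fr_A$ is given on Dieudonn\'e modules by $\sV^{2fn}$, which is $\varpi^{n(d+j)}$ times a bijection on $D^j$. Hence $\psi t^{-n}$ is an isomorphism.
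\end{proof}

\section{Frobenius on the transcendental cohomology}\label{sec:transcendental}

\subsection{The congruence relation at the generic point}
Let $T$ be the Hecke correspondence on $X_K$ given by the double coset of $\mathrm{diag}(\varpi,1,\varpi^{-1})$ at $v$, in a basis where the hermitian form is antidiagonal. It sends a geometric point to the sum of the targets of those $w$-isogenies $\psi$, other than isomorphisms, for which $\varpi\psi^{\pm1}$ are isogenies of $w$-divisible groups.

This correspondence is symmetric, so it is self-adjoint for the Petersson product on harmonic forms. It thus acts semisimply on cohomology. It also preserves each geometric component, since $\mathrm{diag}(\varpi,1,\varpi^{-1})$ has determinant $1$.

Fix a connected component $\cY$ of $\cX$. Its special fibre $Y$ is a smooth, projective, geometrically connected surface over $k$. From now on let $\kappa$ be an algebraic closure of $k(Y)$, and call $x\in Y(\kappa)$ \emph{generic} if it lies over the generic point of $Y$.

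Let $C\subset\cY_L\times\cY_L$ be an integral surface that is finite over the first factor, and let $\overline{C}$ be its specialisation, a $2$-cycle on $Y\times Y$. The local ring of $\cY$ at the generic point of $Y$ is a discrete valuation ring. Over it, the closure of $C$ is proper, torsion-free and, by dimension, quasi-finite. It is therefore finite and flat. Hence, for generic $x$,
\begin{equation}\label{eq:any lift}
\overline{C}(x)\ \text{is the reduction of the $0$-cycle }C(\tilde x),\ \text{for \emph{every} lift $\tilde x$ of $x$.}
\end{equation}
Here $\tilde x$ takes values in any complete discrete valuation ring, flat over $\cO$, with residue field $\kappa$. By linearity, \eqref{eq:any lift} applies to every polynomial in $T$.

\begin{proposition}\label{prop:congruence}
There exist $P\in\Z[X]$ and integers $a,b\geq1$ such that for all generic $x$,
\[
\overline{P(T)}(x)=a\,[\Fr(x)]+b\,[\Fr^{-1}(x)].
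\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dense}, $x$ is ordinary. Let $\tilde x$ be the lift from Lemma \ref{lem:split}(3). The $w$-isogenies defining $T(\tilde x)$ reduce to $w$-isogenies out of $x$, so Proposition \ref{prop:isogenies}(1) gives
\begin{equation}\label{eq:T}
\overline{T}(x)=\alpha[x_1]+\beta[x]+\gamma[x_{-1}]
\end{equation}
for some integers $\alpha,\beta,\gamma\geq0$. The quasi-isogenies $t^{\pm1}$ lift to $\tilde x$, where they define points of $T(\tilde x)$ reducing to $x_{\pm1}$. Hence $\alpha,\gamma\geq1$, and $x_{\pm1}$ lie on $Y$.

The points $x_{\pm1}$ are again generic. Indeed, if either were defined over an algebraically closed subfield of $\kappa$ of smaller transcendence degree, then so would be $x=(x_{\pm1})_{\mp1}$. By induction all the $x_m$ are generic. They are distinct, since by Proposition \ref{prop:isogenies}(2) a coincidence would make $x$ periodic under $\Fr$. The group $\mathrm{Aut}(\kappa/k)$ permutes the generic points transitively, so $\alpha,\beta,\gamma$ do not depend on $x$.

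Write $S[x_m]=[x_{m+1}]$. As \eqref{eq:any lift} holds for every lift, we may iterate \eqref{eq:T} to obtain
\[
\overline{P(T)}(x)=P(\alpha S+\beta+\gamma S^{-1})[x]
\]
for every polynomial $P$. The product of $\alpha S$ and $\gamma S^{-1}$ is an integer, so the sum of their $n$th powers is an integral polynomial in their sum. We can thus choose $P$ with
\[
P(\alpha S+\beta+\gamma S^{-1})=\alpha^nS^n+\gamma^nS^{-n}.
\]
The result follows from Proposition \ref{prop:isogenies}(2).
\end{proof}

\subsection{Bounding the Jordan blocks}
Let $\h^2(Y)$ denote the $\ell$-adic cohomology of $Y_{\overline{k}}$ if $\ell\neq p$, and its rational crystalline cohomology if $\ell=p$. In either case we extend scalars to an algebraically closed field, and let $\phi=\Fr^*$, a linear automorphism. Let $\h_{\mathrm{alg}}$ be the span of the divisor classes, and $\h_{\mathrm{tr}}$ its orthogonal complement. The intersection pairing on $\mathrm{NS}(Y_{\overline{k}})\otimes\Q$ is non-degenerate, by the Hodge index theorem and Matsusaka's theorem \cite{Mat57}. We therefore have a $\phi$-stable decomposition
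\begin{equation}\label{eq:decomposition}
\h^2(Y)=\h_{\mathrm{alg}}\oplus\h_{\mathrm{tr}}.
\end{equation}
A $2$-cycle $Z$ on $Y\times Y$ acts on $\h^2(Y)$ by $Z_*\xi=\mathrm{pr}_{2*}([Z]\cup\mathrm{pr}_1^*\xi)$.

\begin{lemma}\label{lem:BS}
If $Z(x)=0$ for generic $x$, then $Z_*$ kills $\h_{\mathrm{tr}}$.
\end{lemma}

\begin{proof}
The hypothesis says that no component of $Z$ dominates the first factor. Working over $\overline{k}$, let $Z'$ be a resolution of one component. Then $\mathrm{pr}_1:Z'\to Y$ factors through the normalisation $C'$ of an integral curve $C\subset Y$. If $\xi\in\h_{\mathrm{tr}}$, its pullback to $C'$ has degree $\xi\cdot[C]=0$, and so vanishes. Hence so does its pullback to $Z'$.
\end{proof}

\begin{theorem}\label{thm:square zero}
Assume \emph{(H)}, and let $K$ be as in \S\ref{sec:model}. For every $\ell$, we have $\nu^2=0$ on the Weil--Deligne representation of $\h^2(X_{K,\overline{E}},\Qlb)$ at $w$.
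\end{theorem}

\begin{proof}
By \S\ref{sec:notation}, we may restrict to $W_L$ and treat one component $\cY$ at a time. Up to extension of scalars, the Weil--Deligne representation is then $\h^2(Y)$, with Frobenius acting by $\phi$ and a correspondence acting by its specialisation. For $\ell\neq p$ this is smooth and proper base-change. For $\ell=p$ it is the crystalline comparison theorem, with its compatibility with cycle classes \cite{Tsu99,GM87}. In particular, $\overline{P(T)}_*$ is semisimple.

Let $\Gamma$ be the graph of $\Fr$, and $\Gamma^t$ its transpose. As $\Fr$ is purely inseparable of degree $Q^2$, we have $\Gamma^t(x)=Q^2[\Fr^{-1}(x)]$. By Proposition \ref{prop:congruence}, Lemma \ref{lem:BS} applies to the rational cycle
\[
\overline{P(T)}-a\Gamma-bQ^{-2}\Gamma^t.
\]
Since $\Gamma_*=Q^2\phi^{-1}$ and $\Gamma^t_*=\phi$, we find that
\[
\overline{P(T)}_*=aQ^2\phi^{-1}+bQ^{-2}\phi\qquad\text{on }\h_{\mathrm{tr}}.
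\]
Thus $\h_{\mathrm{tr}}$ is a direct sum of $\phi$-stable eigenspaces for $\overline{P(T)}_*$, and on each of these $\phi$ satisfies a polynomial of degree $2$. So $\nu^2=0$ on $\h_{\mathrm{tr}}$.

The N\'eron--Severi group is finitely generated, so $Q^{-1}\phi$ has finite order on $\h_{\mathrm{alg}}$, and $\nu=0$ there. We conclude by \eqref{eq:decomposition}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The cohomology of Picard modular surfaces}
We now drop (H). We use the following description of the cohomology. It combines Rogawski's classification and base-change for $\U(3)$ \cite[Chs.~13--14]{Rog90} with the calculation of the zeta function in \cite{LR92}. See in particular \cite[Thms.~1.9.1 and 2.2.1]{BR92}, the second of which gives irreducibility in dimension $3$.

\begin{theorem}[Rogawski, Blasius--Rogawski]\label{thm:BR}
There is a Galois and Hecke equivariant decomposition
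\[
\IH^2(X_K)(1)=\bigoplus_{\pi_f}\pi_f^K\otimes M(\pi_f),
\]
indexed by the finite parts of discrete automorphic representations $\pi$ of $\U(\bV)$, such that:
\begin{enumerate}
\item If $m=\dim M(\pi_f)>1$, then $m\leq3$ and $M(\pi_f)$ is irreducible. Up to duality, it is the Galois representation attached to a conjugate self-dual cuspidal summand, on $\GL_m$, of the base-change of $\pi$ to $\GL_3(\A_E)$. This base-change has weight $0$.
\item Every $\Pi$ as in the introduction is the base-change of some $\pi$ with $\dim M(\pi_f)=3$. If $v$ is inert and $\Pi_w$ is unramified, then $\pi_v$ can be taken unramified.
\end{enumerate}
\end{theorem}

The representations in (1), and in particular all the $\rho_\Pi$, are conjugate-orthogonal. To see this, take $s$ to be a complex conjugation in \eqref{eq:B}. By irreducibility, the form $B$ is symmetric or alternating. It is symmetric for $m=3$ because the dimension is odd, and for $m=2$ by the sign theorem of Bella\"iche--Chenevier \cite{BC11}.

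\subsection{Galois representations}

\begin{proposition}\label{prop:no b}
Case \emph{(b)} of Proposition \ref{prop:local} does not occur for $\WD(\rho_\Pi|_{G_{E_w}})$.
\end{proposition}

\begin{proof}
Suppose it does, so that $\rss\cong\chi^{\oplus3}$ and $\nu^2\neq0$. We first reduce to (H). There is a quadratic field extension $F_v'/F_v$ such that $E_wF_v'/F_v'$ is unramified of degree $2$. If $E_w/F_v$ is unramified, any ramified $F_v'$ will do. Otherwise, take the third quadratic subfield of the compositum of $E_w$ with the unramified quadratic extension of $F_v$. By weak approximation, there is a totally real quadratic extension $F'/F$ with
\[
F'\otimes_FF_v\cong F_v',\qquad F'\otimes_FF_u\cong E\otimes_FF_u\quad\text{for all other }u\mid p.
\]
Then $EF'/F'$ satisfies (H) at the unique place above $v$. The base-change of $\Pi$ to $EF'$ is conjugate self-dual of weight $0$, and it is cuspidal because $3$ is odd \cite{AC89}. By \S\ref{sec:notation} and Proposition \ref{prop:local}, it is still in case (b). We may thus assume (H).

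Next we make $\Pi_w$ unramified. As $\chi$ is trivial on $F_v^\times$, we have $\chi(z)=\xi_v(z/z^c)$ for a finite order character $\xi_v$ of the compact group $\U(1)(F_v)$. This group embeds in the profinite group $\U(1)(F)\backslash\U(1)(\A_{F,f})$, so $\xi_v$ extends to a finite order character $\xi$ of the latter. Twisting $\Pi$ by $z\mapsto\xi(z/z^c)^{-1}$ preserves our hypotheses and makes $\chi$ trivial. Then $\Pi_w$ is unramified, by \eqref{eq:lgc}.

By Theorem \ref{thm:BR}, either $\rho_\Pi$ or its dual is now a subrepresentation of $\h^2(X_{K,\overline{E}},\Qlb(1))$, for some $K$ as in \S\ref{sec:model}. Theorem \ref{thm:square zero} gives $\nu^2=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\nu\neq0$, then by Propositions \ref{prop:local} and \ref{prop:no b} we are in case (a). By \eqref{eq:lgc}, $\Pi_w$ is then exceptional.
\end{proof}

\subsection{Surfaces}

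\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose $\pi_f^K\neq0$, and that $\nu\neq0$ on $M(\pi_f)$. Then $M(\pi_f)$ is conjugate-orthogonal of dimension $2$ or $3$. By Propositions \ref{prop:local} and \ref{prop:no b}, $\nu$ is supported on the $\chi$-isotypic part for a conjugate-symplectic character $\chi$.

The representation $\pi_v$ has an Iwahori-fixed vector. It is therefore a subquotient of the principal series attached to a character $(\chi_1,\chi_2)$ of $E_w^\times\times\U(1)(F_v)$ that is trivial on the parahoric subgroup
\[
\cO_{E_w}^\times\times\{z/z^c:z\in\cO_{E_w}^\times\}.
\]
The cuspidal support of its base-change consists of $\chi_1$, $(\chi_1^c)^{-1}$ and $z\mapsto\chi_2(z/z^c)$, all of which are unramified. By Theorem \ref{thm:BR}(1) and local-global compatibility, $\chi$ is unramified.

If $v$ ramifies in $E$, no unramified character is conjugate-symplectic, which proves (1). If $v$ is inert, the only one sends $\varpi$ to $-1$. Undoing the Tate twist, $\nu$ is then supported on the generalised eigenspace of $-q^2$ in $\IH^2(X_K)$, which proves (2).
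\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The second cohomology of $Y$ is the direct sum of $\IH^2(X_K)$ and the span of the boundary curves, if there are any. Frobenius is semisimple on the latter. It is also semisimple in degrees $0$ and $4$, and in degrees $1$ and $3$ by Weil's theorem and duality. Thus (1) follows from Theorem \ref{thm:B}(1).

For (2), let $m$ be the degree of $k$ over the residue field of $w$. The order of the pole is the dimension of the generalised eigenspace of $q^{2m}$ for the Frobenius of $k$ on $\h^2$. This space is the sum of the generalised eigenspaces of $\zeta q^2$, with $\zeta^m=1$, for the Frobenius at $w$. As $m$ is odd, $\zeta\neq-1$. By Theorem \ref{thm:B}(2), it is therefore a true eigenspace, and so equals the space of Tate classes.
\end{proof}

\begin{thebibliography}{GGP12}

\bibitem[AC89]{AC89} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton, 1989.

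\bibitem[Arz09]{Arz09} K.~Arzdorf, On local models with special parahoric level structure, \emph{Michigan Math. J.} 58 (2009).

\bibitem[BC11]{BC11} J.~Bella\"iche and G.~Chenevier, The sign of Galois representations attached to automorphic forms for unitary groups, \emph{Compos. Math.} 147 (2011).

\bibitem[BR92]{BR92} D.~Blasius and J.~Rogawski, Tate classes and arithmetic quotients of the two-ball, in \cite{LR92}.

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, Remarks on correspondences and algebraic cycles, \emph{Amer. J. Math.} 105 (1983).

\bibitem[BW06]{BW06} O.~B\"ultel and T.~Wedhorn, Congruence relations for Shimura varieties associated to some unitary groups, \emph{J. Inst. Math. Jussieu} 5 (2006).

\bibitem[Car12]{Car12} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012).

\bibitem[Car14]{Car14} A.~Caraiani, Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).

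\bibitem[CE98]{CE98} R.~Coleman and B.~Edixhoven, On the semi-simplicity of the $U_p$-operator on modular forms, \emph{Math. Ann.} 310 (1998).

\bibitem[Del73]{Del73} P.~Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in \emph{Modular functions of one variable II}, Lecture Notes in Math. 349, Springer, 1973.

\bibitem[FN19]{FN19} K.~Fayad and J.~Nekov\'a\v{r}, Semisimplicity of certain Galois representations occurring in \'etale cohomology of unitary Shimura varieties, \emph{Amer. J. Math.} 141 (2019).

\bibitem[GGP12]{GGP12} W.~T.~Gan, B.~Gross and D.~Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, \emph{Ast\'erisque} 346 (2012).

\bibitem[GM87]{GM87} H.~Gillet and W.~Messing, Cycle classes and Riemann--Roch for crystalline cohomology, \emph{Duke Math. J.} 55 (1987).

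\bibitem[Lee22]{Lee22} S.~Y.~Lee, Semisimplicity of \'etale cohomology of certain Shimura varieties, arXiv:2206.07283.

\bibitem[LR92]{LR92} R.~Langlands and D.~Ramakrishnan (eds.), \emph{The zeta functions of Picard modular surfaces}, CRM, Montr\'eal, 1992.

\bibitem[Mat57]{Mat57} T.~Matsusaka, The criteria for algebraic equivalence and the torsion group, \emph{Amer. J. Math.} 79 (1957).

\bibitem[Moo04]{Moo04} B.~Moonen, Serre--Tate theory for moduli spaces of PEL type, \emph{Ann. Sci. \'Ecole Norm. Sup.} 37 (2004).

\bibitem[Rog90]{Rog90} J.~Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Stud. 123, Princeton, 1990.

\bibitem[RSZ20]{RSZ20} M.~Rapoport, B.~Smithling and W.~Zhang, Arithmetic diagonal cycles on unitary Shimura varieties, \emph{Compos. Math.} 156 (2020).

\bibitem[RSZ21]{RSZ21} M.~Rapoport, B.~Smithling and W.~Zhang, On Shimura varieties for unitary groups, \emph{Pure Appl. Math. Q.} 17 (2021).

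\bibitem[RZ96]{RZ96} M.~Rapoport and T.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton, 1996.

\bibitem[Tat94]{Tat94} J.~Tate, Conjectures on algebraic cycles in $\ell$-adic cohomology, in \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 1, AMS, 1994.

\bibitem[Tsu99]{Tsu99} T.~Tsuji, $p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case, \emph{Invent. Math.} 137 (1999).

\bibitem[TX19]{TX19} Y.~Tian and L.~Xiao, Tate cycles on some quaternionic Shimura varieties mod $p$, \emph{Duke Math. J.} 168 (2019).

\bibitem[XZ17]{XZ17} L.~Xiao and X.~Zhu, Cycles on Shimura varieties via geometric Satake, arXiv:1707.05700.

\end{thebibliography}

\end{document}
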